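# Arbitrarily Deep Hierarchies for Two-Dimensional Hyperbolic Special Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** By theorems of Agol and Wise, a cubulated hyperbolic group virtually has a quasiconvex hierarchy and virtually embeds in a right-angled Artin group. We show that the dimension of the group bounds neither the length of the hierarchy nor the dimension of the Artin group. For every $n$, we construct a hyperbolic compact special group with a $2$-dimensional classifying space, no finite index subgroup of which acts properly on an $n$-dimensional CAT(0) cube complex or has a hierarchy of length $n$. These groups have no virtual hierarchy over free groups, of any length. We use them to build closed aspherical $4$-manifolds with hyperbolic virtually special fundamental group, no finite cover of which can be cut into simply connected pieces along $\pi_1$-injective $3$-manifolds.

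## 1 Introduction

### 1.1 Background, History and Motivation

A **hierarchy** decomposes a group by splitting it as a graph of groups, splitting the vertex groups in turn, and continuing for finitely many steps. Hierarchies are the basis of most inductive arguments about special cube complexes. For hyperbolic groups, their existence is understood:

**Theorem 1.1** ([Ago13, Theorem 1.1], [Wis21, Theorem 13.3]). *For a hyperbolic group $G$, the following are equivalent:*

1. *$G$ acts properly and cocompactly on a CAT(0) cube complex;*
2. *$G$ is virtually compact special;*
3. *$G$ can be built from the trivial group, through hyperbolic groups, by passing to finite index overgroups and forming amalgams and HNN extensions over quasiconvex subgroups.*

Such groups virtually embed in right-angled Artin groups [HW08]. Agol, Groves and Manning [AGM16] constructed virtual hierarchies adapted to a peripheral structure, and Einstein [Ein19] extended their construction to relatively hyperbolic virtually special groups. These hierarchies are obtained by cutting along the hyperplanes of a large finite cover. The constructions give no control on the number of steps, and no reason for the edge groups to be simpler than $G$.

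In the classical examples, the edge groups have lower dimension. Haken $3$-manifolds are cut along surfaces, and the Magnus–Moldavanskii hierarchy of a one-relator group has free edge groups. The walls of a $C'(1/6)$ complex are trees [Wis04]. A $2$-dimensional hyperbolic special group with vanishing second $\ell^2$-Betti number is virtually free-by-cyclic [KL24]. Coarse geometry points the same way: every hyperbolic group of cohomological dimension $2$ embeds quasi-isometrically in a product of two trees [BM91, BDS07].

Special groups have a very rich supply of finite covers. It is therefore natural to ask whether some finite index subgroup always has a hierarchy or a cubulation whose complexity is controlled by the dimension of the group.

The closest earlier result is due to Jankiewicz [Jan19]. For each $n$, she constructed a $C'(1/6)$ group that acts properly on no $n$-dimensional CAT(0) cube complex. Her obstruction comes from short words in the generators, and it does not apply to deep finite index subgroups. The distinction matters, since Bridson [Bri01] showed that cubical dimension can drop in a subgroup of index $2$. Among non-hyperbolic groups, Crisp [Cri02] found a dimension gap of one that survives in finite index, and Kropholler and O'Donnell [KO19] obtained large gaps using products. We know of no earlier cubulated hyperbolic group for which any gap survives in every finite index subgroup.

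The main result answers the question negatively in the lowest possible dimension.

**Theorem 1.** *For every $n\ge 1$ there is a hyperbolic compact special group $G$ with a finite $2$-dimensional classifying space such that:*

1. *Every action of a finite index subgroup of $G$ on a CAT(0) cube complex of dimension at most $n$ has a vertex stabilizer of cohomological dimension $2$. In particular, no finite index subgroup acts properly on such a complex or embeds in a right-angled Artin group of dimension at most $n$.*
2. *Every virtual hierarchy for $G$ of length at most $n$ has a terminal group of cohomological dimension $2$.*
3. *Every virtual hierarchy for $G$ that terminates in free groups, whatever its length, has an edge group of cohomological dimension $2$.*

Here a virtual hierarchy may pass to finite index and use arbitrarily many edges at every level. Its edge groups need not be quasiconvex or finitely generated; see Definition 2.1.

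All three statements follow from a lower bound on one invariant, modeled on inductive dimension in topology.

**Definition 1.2.** Let $\mathcal D_0$ be the class of finite groups. For $n\geq1$, let $\mathcal D_n$ be the smallest class of groups that contains $\mathcal D_{n-1}$ and is closed under the following operations.

1. If $G$ has a finite index subgroup in $\mathcal D_n$, then $G\in\mathcal D_n$.
2. If $G$ acts on a CAT(0) cube complex with vertex stabilizers in $\mathcal D_n$ and hyperplane stabilizers in $\mathcal D_{n-1}$, then $G\in\mathcal D_n$.

The **depth** of $G$ is the least $n$ with $G\in\mathcal D_n$, or $\infty$ if there is none.

For instance, every $C'(1/6)$ group has depth at most $2$.

**Theorem 2.** *For every $n$ there is a hyperbolic compact special group of depth greater than $n$ that has a finite $2$-dimensional classifying space.*

Theorem 1.1 was the key to the Virtual Haken Conjecture. Its conclusions do not yield hierarchies along hypersurfaces in dimension $4$:

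**Theorem 3.** *For every $n\ge4$ there is a closed aspherical $4$-manifold $M$ whose fundamental group is hyperbolic, virtually compact special and of depth greater than $n$. No finite cover of $M$ is homotopy equivalent to a non-positively curved cube complex of dimension at most $n$. No finite cover of $M$ can be reduced to simply connected pieces by successive cuts along two-sided $\pi_1$-injective compact $3$-manifolds.*

In particular, $M$ is not virtually Haken in the sense of Foozwell and Rubinstein [FR11]. Aspherical manifolds that are not virtually Haken were already known through a different obstruction, the topology at infinity of the universal cover [Foo11].

### 1.2 Outline

Section 2 records the basic properties of depth.

Section 3 constructs cubes $Q_k$ of large dimension, each containing many widely separated faces of the form $[0,1]\times Q_{k-1}$. It then studies the ways in which a wall can cut $Q_k$, using a form of bootstrap percolation (compare [BB06]).

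Section 4 glues copies of $Q_k$ at random to build a complex that contains many copies of the previous complex times an interval. The gluing locus in each cube is homotopy equivalent to a graph, so the resulting groups are $2$-dimensional.

Section 5 introduces dense subgroups, a class that contains the finite index subgroups and is suited to induction. Section 6 replaces density, which is an average condition, by a condition that holds at every vertex.

Section 7 shows that in any cubical action, this condition passes to a vertex stabilizer, or else a hyperplane stabilizer contains a dense subgroup of the previous level. Theorems 1 and 2 follow. Section 8 proves Theorem 3.

The principle that expansion in links constrains cocycles goes back to Garland [Gar73]. Our use of it through locally minimal cuts is in the spirit of [KKL16] and [DELLM22]. The extremal argument of Section 6 is an analog of the Komlós–Szemerédi method for finding an expander inside a graph [KS96].

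## 2 Hierarchies and Depth

Groups act on cube complexes by cubical automorphisms. We do not assume local finiteness, finite dimension or cocompactness unless we say so. Distances are measured in the $1$-skeleton, and the trivial group counts as free.

**Definition 2.1.** A **virtual hierarchy of length $0$** for $G$ consists of $G$ alone, which is its **terminal group**. A **virtual hierarchy of length $n$** for $G$ is a splitting of a finite index subgroup of $G$ as a graph of groups, together with a virtual hierarchy of length $n-1$ for each vertex group. Its terminal groups are the terminal groups of these hierarchies, and its **edge groups** are those of all the splittings involved.

This includes the hierarchies of Theorem 1.1 and the faithful hierarchies of [Ein19, Section 3.2].

**Lemma 2.2.**

1. *If $H\le G$, then $\operatorname{depth}H\le\operatorname{depth}G$, with equality if $H$ has finite index.*
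2. *If $G$ acts on a CAT(0) cube complex of dimension at most $n$ with vertex stabilizers of depth at most $j$, then $\operatorname{depth}G\le n+j$.*
3. *If $G$ has a virtual hierarchy of length $n$ with terminal groups of depth at most $j$, then $\operatorname{depth}G\le n+j$.*
4. *If $G$ has a virtual hierarchy with edge groups of depth at most $j$ and terminal groups of depth at most $j+1$, then $\operatorname{depth}G\le j+1$.*

*Proof.* For (1), consider the class of groups all of whose subgroups lie in $\mathcal D_n$. It contains $\mathcal D_{n-1}$ by induction, and it is closed under both operations of Definition 1.2. So it contains $\mathcal D_n$. Equality in finite index follows from the first operation.

For (2), induct on $n$, the case $n=0$ being trivial. A hyperplane stabilizer acts on its hyperplane, which has dimension at most $n-1$. Each vertex stabilizer of this action has a subgroup of index at most $2$ that fixes a vertex of the original complex. Hence hyperplane stabilizers have depth at most $n-1+j$.

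Statements (3) and (4) follow by induction on the length, applying (2) and Definition 1.2 respectively to Bass–Serre trees. ∎

In particular, free groups have depth at most $1$, and fundamental groups of compact surfaces have depth at most $2$.

## 3 Marked Cubes

We first fix an absolute constant. Logarithms are natural, and $\mathrm e$ denotes their base.

**Notation 3.1.** Fix $\eta\in(0,10^{-3}]$ such that for all $\alpha\in(0,0.6]$, with $t=\min\{4,5\eta/\alpha\}$,
$$\eta\log\frac{\mathrm e}{\eta\alpha}+t\log\frac{4\mathrm e}{t}<\frac1{18}\log\frac1\alpha.\tag{3.1}$$

Such an $\eta$ exists. The left side is at most $4.01+10^{-3}\log(1/\alpha)$, so (3.1) holds when $\log(1/\alpha)\ge80$. On the remaining compact range of $\alpha$, the left side tends to $0$ uniformly as $\eta\to0$.

### 3.1 Templates

The **directions** of a face of $[0,1]^N$ are the coordinates that vary on it.

**Definition 3.2.** The **template** $Q_0$ is the square $[0,1]^2$, with no marked faces. For $k\ge1$, put $m=1+\dim Q_{k-1}$. The template $Q_k$ is a cube $[0,1]^N$ with $N\ge4m/\eta$, together with a collection of $m$-dimensional **marked faces**, each identified with $[0,1]\times Q_{k-1}$. The edges $[0,1]\times\{\text{vertex}\}$ of a marked face are its **rungs**. We require:

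- **(T1)** Distinct marked faces are at distance greater than $2m$.
- **(T2)** If $R$ is a face of dimension at least $\eta N/2$ and $v$ is a direction of $R$, then $R$ contains a marked face whose rungs have direction $v$.

**Lemma 3.3.** *Templates exist for all $k$.*

*Proof.* Fix $m$ and let $N$ be large. A *candidate* is an $m$-dimensional face with one of its directions distinguished. For some $\kappa=\kappa(m)$, at most $N^\kappa$ candidates lie within distance $5m$ of a given one.

Select candidates independently with probability $p=N^{-\kappa}/2$. Mark a selected candidate if no other selected candidate lies within distance $2m$ of it, and take its distinguished direction as the direction of the rungs. Then (T1) holds. Each candidate is marked with probability at least $p/2$, and these events are independent for candidates at pairwise distance greater than $5m$.

Given $R$ and $v$ as in (T2), a greedy choice gives at least $2^{\eta N/2-m}N^{-\kappa}$ candidates in $R$ with distinguished direction $v$ at pairwise distance greater than $5m$. The probability that none is marked is at most $\exp(-2^{\eta N/2-m}N^{-2\kappa}/4)$. There are at most $N3^N$ pairs $(R,v)$, so (T2) holds with positive probability. ∎

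Fix the templates once and for all. A **piece** of $Q_k$ is a marked face or an edge that lies in no marked face. Every edge lies in exactly one piece. Two edges are **independent** if they lie in different pieces.

**Observation 3.4.** *Among any $m+1$ edges at a vertex of $Q_k$, two are independent. In particular, this holds for any collection of at least $N/2$ edges at a vertex.*

### 3.2 Patterns

In this subsection $k\geq 1$ and $Q=Q_k$.

**Definition 3.5.** A **pattern** is a function from the vertices of $Q$ to $\{0,1\}$. An edge is **cut** if its endpoints have different values. A pattern is **sparse** if, for one of the two values, every vertex has at most $\eta N$ neighbors with that value. This value is unique, and the vertices that take it are called **rare**.

Constant patterns are sparse and have no rare vertices. In a sparse pattern, a rare vertex meets at least $(1-\eta)N$ cut edges, and any other vertex meets at most $\eta N$.

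**Definition 3.6.** A set of edges of $Q$ is **closed** if, whenever it contains two independent edges at a vertex, it contains all edges at that vertex. The **closure** of a set of edges is the smallest closed set containing it.

**Proposition 3.7.** *If a pattern is not sparse, then the closure of its set of cut edges contains all the rungs of some marked face.*

The proof uses the following fact. We write $u+t$ for the neighbor of $u$ in direction $t$.

**Lemma 3.8.** *Let $\Sigma$ be a set of vertices of an $r$-cube such that every vertex has fewer than $r/3$ neighbors in $\Sigma$. Then the vertices outside $\Sigma$ span a connected graph.*

*Proof.* Otherwise, choose $u,u'$ in different components at minimal distance, and let $z$ be a neighbor of $u$ closer to $u'$. There is a direction $t$ with $u+t,\ z+t,\ u'+t\notin\Sigma$. Then $z+t$ lies in the component of $u$, and $u'+t$ lies in the component of $u'$. These two vertices are closer together than $u$ and $u'$, a contradiction. ∎

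*Proof of Proposition 3.7.* Let $S$ be the closure of the set of cut edges, and suppose that no marked face has all of its rungs in $S$. We show that the pattern is sparse. Let $P$ be the set of vertices all of whose edges lie in $S$.

**Claim: every vertex has at most $\eta N/2+m$ neighbors in $P$.**

Suppose $z$ has more. Then $z\in P$ by Observation 3.4. By (T1), at most one marked face lies within distance $m$ of $z$. After discarding the directions of that face, more than $\eta N/2$ directions remain in which $z$ has a neighbor in $P$. Let $R$ be the face at $z$ spanned by these directions.

We show that each vertex $y$ of $R$ lies in $P$, by induction on $j=d(y,z)$. This holds for $j\le1$. For $j\ge2$, the $j$ edges leading from $y$ toward $z$ lie in $S$ by induction. If $j>m$, two of them are independent by Observation 3.4. If $j\le m$, none of them lies in a marked face, so again two are independent. Hence $y\in P$. By (T2), $R$ contains a marked face, and all of its edges lie in $S$. This contradiction proves the claim.

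Let $\Sigma$ consist of $P$ and the vertices of the marked faces. Every vertex has at most $\eta N/2+2m\le\eta N$ neighbors in $\Sigma$. A vertex outside $\Sigma$ meets at most one cut edge.

Suppose that some cut edge is disjoint from $\Sigma$, and let $v$ be its direction. The edges of direction $v$ are the vertices of an $(N-1)$-cube, and each has at most $2\eta N<(N-1)/3$ neighbors that meet $\Sigma$. If such an edge is cut and disjoint from $\Sigma$, then no other edge at its endpoints is cut, so all its neighbors in the $(N-1)$-cube are cut. By Lemma 3.8, every edge of direction $v$ disjoint from $\Sigma$ is cut. Every edge of direction $v$ is a neighbor of one of these, so all edges of direction $v$ are cut. By (T2) with $R=Q$, these include the rungs of a marked face, a contradiction.

So every cut edge meets $\Sigma$. By Lemma 3.8 the pattern is constant outside $\Sigma$, and hence it is sparse. ∎

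## 4 Two-Dimensional Groups from Large Cubes

### 4.1 Random Partitions

For $\lambda\in(0,1)$, put $d(\lambda)=\lceil 4(3+\log(1/\lambda))/\lambda\rceil$. The following is a standard form of expansion.

**Lemma 4.1.** *Fix $d_1,d_2\ge d(\lambda)$. Choose two independent uniformly random partitions of a set of size $D$, into classes of size $d_1$ and $d_2$ respectively. With probability tending to $1$ as $D\to\infty$,*
$$|A\cap B|\le \frac{8|A||B|}{D}+\lambda(|A|+|B|)\tag{4.1}$$
*whenever $A$ is a union of classes of the first partition and $B$ is a union of classes of the second.*

*Proof.* Number the classes of each partition at random. By symmetry, it suffices to treat $|B|\le|A|=a=\alpha D$ with $a\geq1$. For a given $a$, there are at most $(\mathrm e/\alpha)^{2a/d(\lambda)}$ choices for the two sets of class numbers.

For each choice, $|A\cap B|$ is hypergeometric with mean $\mu=|A||B|/D\le\alpha a$. Put $s=8\mu+\lambda a$ and $q=\min\{1/\mathrm e,\ \mathrm e\alpha/\lambda\}$. The Chernoff bound gives
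$$\Pr(|A\cap B|\ge s)\le(\mathrm e\mu/s)^s\le q^{\lambda a}.$$
Also $\mathrm e/\alpha\le \mathrm e^2/(\lambda q)\le q^{-3-\log(1/\lambda)}$, so the number of choices is at most $q^{-\lambda a/2}$. The probability of failure is therefore at most
$$\sum_{a\ge1}\min\Big\{\frac1{\mathrm e},\frac{\mathrm ea}{\lambda D}\Big\}^{\lambda a/2},$$
which tends to $0$ by dominated convergence. ∎

### 4.2 Models

**Definition 4.2.** A **$\lambda$-model of level $k$** is a cube complex $X$ with a map to $Q_k$, built from the following data.

1. If $k\ge1$, a $\lambda$-model $X'$ of level $k-1$, whose data are written with primes.
2. A nonempty finite set $\Omega$, of size $D$.
3. For each piece of $Q_k$, a partition of $\Omega$ into **blocks**. If the piece is an edge, its blocks have size $d(\lambda)$. If it is a marked face $F$, each block comes with a bijection to $\Omega'$, and the image of an element is its **$F$-label**.
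4. A subset $\Omega_0\subseteq\Omega$ with $|\Omega_0|\ge D/2$, such that all labels of elements of $\Omega_0$ lie in $\Omega_0'$.

Each edge $e$ of $Q_k$ determines a partition of $\Omega$ into **$e$-classes** of a common size $d_e\ge d(\lambda)$. If $e$ is a piece or a rung, the $e$-classes are the blocks of the piece containing $e$. In particular, $d_e=D'$ for a rung. If $e=\{i\}\times e'$ lies in a marked face $[0,1]\times Q_{k-1}$, the $e$-classes are the copies of the $e'$-classes of $\Omega'$ in the blocks of that face. We require:

- **(M1)** The bipartite incidence graph between $\Omega_0$ and the blocks of all pieces has no cycle of length at most $8$.
- **(M2)** If $e,e'$ are independent, then (4.1) holds for every union $A$ of $e$-classes and every union $B$ of $e'$-classes.

The complex $X$ is assembled as follows. Its vertices are the vertices of $Q_k$. For each block $b$ of a piece that is an edge, attach a copy $X_b$ of that edge. For each block $b$ of a marked face $F$, attach a copy $X_b$ of $[0,1]\times X'$ by identifying its vertices with those of $F$.

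Finally, for each $\omega\in\Omega_0$, attach a copy of $Q_k$, called a **chamber** and also denoted $\omega$. Each piece of the chamber is glued into $X_b$, where $b$ is the block of that piece containing $\omega$. A marked face $F$ is glued onto $[0,1]\times\omega'$, where $\omega'$ is the $F$-label of $\omega$.

Every cube of $X$ maps isomorphically onto a face of $Q_k$. By induction, the edges of $X$ over $e$ correspond bijectively to the $e$-classes, and the chamber $\omega$ contains the edge given by its own class.

**Proposition 4.3.** *For all $k$, all $\lambda\in(0,1)$ and all $\epsilon\in(0,\frac12]$, there is a $\lambda$-model of level $k$ with $|\Omega_0|\ge(1-\epsilon)D$.*

*Proof.* If $k\geq 1$, choose $X'$ by induction with $|\Omega'\setminus\Omega_0'|/D'$ so small that at most $\epsilon D/2$ elements of $\Omega$ will have a label outside $\Omega_0'$. Let $D$ be a large multiple of the block sizes. Choose the partitions and labelings uniformly at random, independently for different pieces.

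For each edge $e$, the partition into $e$-classes is uniformly distributed, and independent edges give independent partitions. By Lemma 4.1, (M2) holds with probability tending to $1$.

A cycle of length $2j$ in the incidence graph between $\Omega$ and the blocks is specified by $j$ elements and $j$ pieces. It requires each of $j$ pairs of elements to share a block, and pairs that belong to the same piece are disjoint. This has probability $O(D^{-j})$. So the expected number of cycles of length at most $8$ is bounded as $D\to\infty$, and with probability tending to $1$ there are fewer than $\epsilon D/2$ of them.

Obtain $\Omega_0$ by deleting one element from each such cycle, and deleting all elements with a label outside $\Omega_0'$. ∎

### 4.3 The Geometry of Models

A flag simplicial complex is **flag-no-square** if every embedded cycle of length $4$ has a diagonal. A simply connected finite-dimensional cube complex with flag-no-square links is CAT(0) and hyperbolic; see [Gro87, Section 4.2.C] and [Dav08, Appendix I.6].

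**Proposition 4.4.** *Let $X$ be a model. Then:*

1. *The links of $X$ are flag-no-square. Hence $X$ is non-positively curved and $\pi_1X$ is hyperbolic.*
2. *Each inclusion $X_b\to X$ is $\pi_1$-injective.*
3. *$X$ is homotopy equivalent to a finite $2$-complex.*

*Proof.* We induct on the level. Let $L$ be the link of a vertex $y$ of $X$. It contains the pairwise disjoint links $L_b$ of $y$ in the subcomplexes $X_b$ that contain $y$. Each $L_b$ is a point or a cone on a link of $X'$, so it is flag-no-square. Each chamber $\omega$ contributes a simplex $\sigma_\omega$, which is the join of its intersections with those $L_b$ for which $\omega\in b$.

Call an edge of $L$ *crossing* if its endpoints lie in different $L_b$. By (M1), two blocks share at most one element of $\Omega_0$. So the endpoints of a crossing edge lie in a unique $\sigma_\omega$. It follows that $L$ is simplicial and that each $L_b$ is a full subcomplex.

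A cycle of length at most $4$ in $L$ determines a closed path of length at most $8$ in the incidence graph: a crossing edge of $\sigma_\omega$ from $L_b$ to $L_{b'}$ gives the path $b,\omega,b'$. By (M1), the image of this closed path is a tree. So if the cycle contains one crossing edge of $\sigma_\omega$, then it contains another, and at least three of its vertices lie in $\sigma_\omega$.

Consequently, a clique that contains a crossing edge of $\sigma_\omega$ lies in $\sigma_\omega$, and a $4$-cycle that contains a crossing edge has a diagonal. Cliques and cycles without crossing edges lie in a single $L_b$. This proves (1). Since each $L_b$ is full, $X_b\to X$ is a local isometry, which proves (2).

For (3), let $X^\circ=\bigcup_b X_b$. This is obtained from the disjoint union of the $X_b$ by identifying vertices, so it is homotopy equivalent to a wedge of circles and copies of $X'$. By induction it is homotopy equivalent to a finite $2$-complex.

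Each chamber is attached to $X^\circ$ along the union $R$ of the pieces of $Q_k$. Collapsing the disjoint marked faces shows that $R$ is homotopy equivalent to a connected graph. Attaching $2$-cells to $R$ along a basis of $\pi_1R$ gives a contractible complex, and any two contractible complexes containing $R$ are homotopy equivalent relative to $R$. So, up to homotopy equivalence, attaching a chamber amounts to attaching finitely many $2$-cells. ∎

## 5 Dense Subgroups

We keep the following hypotheses through Section 7.1.

**Hypotheses 5.1.** Let $X$ be a $\lambda$-model of level $k$ with universal cover $\tilde X$. Put $G=\pi_1X$, $Q=Q_k$ and $N=\dim Q$. If $k\ge1$, put $G'=\pi_1X'$. Covers of $X$ need not be connected. The chambers of a cover are the lifts of the chambers of $X$.

Since the templates are fixed, a constant that depends on $k$ may depend on $N$. It may not depend on $\lambda$, $D$ or $X$.

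Put $d_y=D$ for each vertex $y$ of $Q$. For each vertex or edge $c$ of $Q$, a cell over $c$ in a cover of $X$ lies in at most $d_c$ chambers. If $y$ is an endpoint of $e$, each vertex over $y$ meets exactly $D/d_e$ edges over $e$.

Condition (M2) is local, so it passes to covers. Let $e,e'$ be independent edges at $y$, and let $\mathcal Z$ be a set of chambers sharing a vertex over $y$. If these chambers use at most $\alpha D/d_e$ edges over $e$ and at most $\beta D/d_{e'}$ edges over $e'$, then
$$|\mathcal Z|\le D\big(8\alpha\beta+\lambda(\alpha+\beta)\big).\tag{5.1}$$

**Definition 5.2.** A **family** is a finite nonempty set $\mathcal Z$ of chambers in a cover of $X$. For a vertex or edge $c$ of $Q$, let $n_c(\mathcal Z)$ be the number of cells over $c$ used by $\mathcal Z$. The **spread** of $\mathcal Z$ at $c$ is
$$s_c(\mathcal Z)=\frac{d_c\,n_c(\mathcal Z)}{|\mathcal Z|}\ \geq 1.$$
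A subgroup $H\le G$ is **$K$-dense** if $H\backslash\tilde X$ contains a family with $\sum_y s_y(\mathcal Z)\le K$, where $y$ runs over the vertices of $Q$.

Note that $s_e(\mathcal Z)\le s_y(\mathcal Z)$ when $y$ is an endpoint of $e$. The group $G$ itself is $2^{N+1}$-dense, because $|\Omega_0|\geq D/2$.

**Lemma 5.3.** *If $k=0$ and $\lambda\le1/K$, then every $K$-dense subgroup $H$ is infinite.*

*Proof.* Here $X$ is a square complex. A family $\mathcal Z$ witnessing density uses at most $4K|\mathcal Z|/d(\lambda)<|\mathcal Z|$ edges. Its squares therefore support a nonzero $2$-cycle, so $H\backslash\tilde X$ is not contractible. Thus $H$ is a nontrivial subgroup of the torsion-free group $G$. ∎

The next lemma shows that bounded spread propagates according to the rule of Definition 3.6.

**Lemma 5.4.** *For $k\ge1$ and $K\geq1$, there are $K^*$ and $\lambda^*>0$, depending only on $k$ and $K$, with the following property. Suppose $\lambda\le\lambda^*$, and let $\mathcal Z$ be a family with spread at most $K$ at every edge of a set $S$. Then some subfamily of $\mathcal Z$ has spread at most $K^*$ at every edge of the closure of $S$.*

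*Proof.* Let $e,e'\in S$ be independent edges at $y$, and assume $\lambda\le1/(8K)$. For a vertex $x$ over $y$, let $\alpha_xD/d_e$ and $\beta_xD/d_{e'}$ be the numbers of edges at $x$ over $e$ and $e'$ used by $\mathcal Z$. Both $\sum_x\alpha_x$ and $\sum_x\beta_x$ are at most $K|\mathcal Z|/D$.

By (5.1), the number of chambers of $\mathcal Z$ at vertices with $\alpha_x<1/(32K)$ is at most
$$\Big(\frac{8}{32K}+2\lambda\Big)K|\mathcal Z|\le\frac{|\mathcal Z|}2.$$
Discard these chambers. The remaining family uses at most $32K^2|\mathcal Z|/D$ vertices over $y$. So it has spread at most $64K^2$ at $y$, and hence at every edge at $y$. Its spread at the edges of $S$ is at most $2K$.

The closure of $S$ is reached after at most $2^N$ such steps, each of which replaces $K$ by $64K^2$. ∎

**Lemma 5.5.** *Let $k\ge1$. Suppose a cover $Y$ of $X$ contains a family with spread at most $K$ at every rung of a marked face $F$. Then the fundamental group of some component of $Y$ contains a subgroup isomorphic to a $2^NK$-dense subgroup of $G'$.*

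*Proof.* Pull $Y$ back to the disjoint union of the $X_b$, where $b$ runs over the blocks of $F$. The result is $[0,1]\times Y'$ for a cover $Y'$ of $X'$.

The face over $F$ of a chamber of $Y$ is $[0,1]$ times a chamber of $Y'$. Distinct chambers of $Y$ give distinct chambers of $Y'$, because an element of $\Omega$ is determined by its block and its $F$-label. The vertices of $Y'$ correspond to the edges of $Y$ over the rungs of $F$, and $d_e=D'$ for a rung $e$.

We thus obtain a family in $Y'$ with spread at most $K$ at every vertex of $Q_{k-1}$. The sum of these spreads is $D'$ times the ratio of vertices to chambers, and it is at most $2^NK$. The same bound then holds for the part of the family in some component of $Y'$. By Proposition 4.4(2), the fundamental group of this component injects into that of a component of $Y$. ∎

## 6 Stable Configurations

A family of bounded spread may be poorly connected at some of its vertices. A wall can then pass through those vertices while barely entering any chamber. The goal of this section is to split such vertices in advance, without losing density. Throughout, $k\ge1$.

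**Definition 6.1.** A **configuration** in a cover of $X$ is a finite set $\mathcal Y$ of chambers together with, for each vertex $y$ of $Q$, a partition of $\mathcal Y$ into **$y$-clusters**. The chambers of a $y$-cluster are required to share their vertex over $y$.

For an edge $e=yy'$ of $Q$, two chambers lie in the same **$e$-cluster** if they lie in the same $y$-cluster, lie in the same $y'$-cluster, and share their edge over $e$.

A $y$-cluster $x$ is partitioned into $e$-clusters for each of the $N$ edges $e$ at $y$. Let $\operatorname{Edge}(x)$ be the disjoint union of these $N$ partitions, so that $\sum_{\xi\in\operatorname{Edge}(x)}|\xi|=N|x|$.

**Lemma 6.2.** *Let $\mathcal A$ be a nonempty subset of a $y$-cluster, and put $u=|\mathcal A|/D$. For $\omega\in\mathcal A$ and an edge $e$ at $y$, put $\rho_e(\omega)=|\xi\cap\mathcal A|/d_e$, where $\xi$ is the $e$-cluster of $\omega$. If $e,e'$ are independent edges at $y$, then*
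$$\frac1{|\mathcal A|}\sum_{\omega\in\mathcal A}\rho_e(\omega)\rho_{e'}(\omega)\le8u+2\lambda.$$

*Proof.* Let $\alpha(s)D/d_e$ be the number of $e$-clusters $\xi$ with $|\xi\cap\mathcal A|>sd_e$. Define $\beta(t)$ in the same way for $e'$. Then $\int_0^1\alpha=\int_0^1\beta=u$. By (5.1),
$$\#\{\omega\in\mathcal A:\rho_e(\omega)>s,\ \rho_{e'}(\omega)>t\}\le D\big(8\alpha(s)\beta(t)+\lambda(\alpha(s)+\beta(t))\big).$$
Integrate over $(s,t)\in[0,1]^2$ and divide by $|\mathcal A|=uD$. ∎

Let $h(p)=-p\log p-(1-p)\log(1-p)$ be the entropy function.

**Definition 6.3.** A nonempty configuration is **$\delta$-stable** if:

- **(S1)** Every $e$-cluster has at least $\delta d_e$ chambers.
- **(S2)** For every $y$-cluster $x$ and every $\mathcal A\subseteq x$ with $|\mathcal A|\ge\lambda D$,
$$\sum_{\xi\in\operatorname{Edge}(x)}|\xi|\;h\Big(\frac{|\xi\cap\mathcal A|}{|\xi|}\Big)\ \ge\ \frac N{18}\,|\mathcal A|\log\frac{|x|}{|\mathcal A|}.$$

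A subgroup $H\le G$ is **$\delta$-stable** if $H\backslash\tilde X$ contains a $\delta$-stable configuration.

Condition (S2) says that a vertex cluster cannot be split without splitting many of its edge clusters.

Clusters lift to covers: two lifted chambers lie in the same $y$-cluster if they share their vertex over $y$ and their images lie in the same $y$-cluster. Each lifted cluster maps bijectively onto a cluster. So a finite index subgroup of a $\delta$-stable subgroup is $\delta$-stable. Likewise, the part of a $\delta$-stable configuration that lies in one component of a cover is $\delta$-stable if it is nonempty.

**Proposition 6.4.** *For $k\geq1$ and $K\geq1$, there is $\delta=\delta(k,K)>0$ such that every $K$-dense subgroup of $G$ is $\delta$-stable.*

*Proof.* Let $\mathcal Y_0$ be a family witnessing density. Consider all configurations on subsets $\mathcal Y\subseteq\mathcal Y_0$, including the empty one. For $\omega\in\mathcal Y$ and a vertex or edge $c$ of $Q$, put
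$$\ell_c(\omega)=\log\frac{d_c}{|\text{the $c$-cluster of }\omega|}\ \ge0.$$
Let $E$ be the number of edges of $Q$, and put $C=\log(20N^2)$ and $B=1+(9E/N)\log K$. Define
$$U(\omega)=B+\sum_y\min\Big\{\ell_y(\omega),\ C+\frac4N\sum_{e\ni y}\ell_e(\omega)\Big\}-\frac9N\sum_e\ell_e(\omega).$$
Choose a configuration that maximizes $\Phi=\sum_{\omega\in\mathcal Y}U(\omega)$. Below we use that the minima in $U(\omega)$ cannot decrease when clusters shrink.

**The configuration is nonempty.** Consider $\mathcal Y_0$ with one cluster for each vertex that it uses. By Jensen's inequality, the average of $\ell_e$ is at most $\log s_e(\mathcal Y_0)\le\log K$. So this configuration has $\Phi\ge|\mathcal Y_0|>0$, whereas the empty configuration has $\Phi=0$.

**Condition (S1).** Delete a chamber $\omega$. If its $e$-cluster has $j$ elements, the sum of $\ell_e$ over the other chambers increases by $(j-1)\log\frac j{j-1}\le1$, or by $0$ if $j=1$. So $\Phi$ changes by at least $-U(\omega)-9E/N$, and maximality gives $U(\omega)\ge-9E/N$.

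Each edge has two endpoints, so the second entries of the minima give
$$U(\omega)\le B+2^NC-\frac1N\sum_e\ell_e(\omega).$$
Hence $\ell_e(\omega)\le T:=N(B+2^NC)+9E$ for all $e$ and $\omega$. Thus (S1) holds with $\delta=\mathrm e^{-T}$.

**Condition (S2).** Let $x$ be a $y$-cluster, and let $\mathcal A\subsetneq x$ with $u=|\mathcal A|/D\ge\lambda$. (The case $\mathcal A=x$ is trivial.) Split $x$ into $\mathcal A$ and $x\setminus\mathcal A$, and write $\ell^{+}$ for the new values of $\ell$. Only the edge clusters in $\operatorname{Edge}(x)$ change, and $\sum_\omega\sum_e\ell_e(\omega)$ increases by exactly the left side $\Delta$ of (S2).

By Lemma 6.2, the average of $\rho_e\rho_{e'}$ over $\mathcal A$ is at most $10u$ for each independent pair $e,e'$ at $y$. There are at most $N^2$ such pairs. By Markov's inequality, at least half of the $\omega\in\mathcal A$ satisfy $\rho_e(\omega)\rho_{e'}(\omega)\le20N^2u$ for all of them. Equivalently,
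$$\ell^+_y(\omega)\le C+\ell^+_e(\omega)+\ell^+_{e'}(\omega).$$

Fix such an $\omega$. At least $N/2$ of the edges $e$ at $y$ have $\ell^+_e(\omega)$ at most twice the average of these $N$ numbers. Two of these edges are independent by Observation 3.4. Therefore
$$\ell_y^+(\omega)\le C+\frac4N\sum_{e\ni y}\ell^+_e(\omega).$$
So the new minimum at $y$ equals $\ell^+_y(\omega)=\ell_y(\omega)+\log(|x|/|\mathcal A|)$, while the old one was at most $\ell_y(\omega)$.

Altogether, $\Phi$ changes by at least $\frac12|\mathcal A|\log(|x|/|\mathcal A|)-9\Delta/N$. By maximality this is not positive, which is (S2). ∎

## 7 Actions on CAT(0) Cube Complexes

### 7.1 Descent to a Hyperplane Stabilizer

**Proposition 7.1.** *For $k\ge1$ and $\delta\in(0,1]$, there are $K'$ and $\lambda_0>0$, depending only on $k$ and $\delta$, such that the following hold whenever $\lambda\le\lambda_0$ and $H\le G$ is $\delta$-stable.*

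1. *$H$ contains a subgroup isomorphic to a $K'$-dense subgroup of $G'$.*
2. *If $H$ acts on a CAT(0) cube complex $Z$, then either some vertex stabilizer is $\delta$-stable, or some hyperplane stabilizer contains a subgroup isomorphic to a $K'$-dense subgroup of $G'$.*

The constant $\delta$ does not change in the first alternative of (2). This is what allows us to treat hierarchies of arbitrary length.

*Proof.* Let $\mathcal Y$ be a $\delta$-stable configuration in $H\backslash\tilde X$. By (S1), it has spread at most $1/\delta$ at every edge. So (1) follows from Lemma 5.5, provided $K'\geq 2^N/\delta$. We prove (2) in four steps.

**Step 1: a minimal equivariant map.**

Lift the chambers and clusters of $\mathcal Y$ to $\tilde X$. Write $[\omega]_y$ for the $y$-cluster of a lifted chamber $\omega$. The group $H$ acts freely on the vertex clusters, so there are $H$-equivariant maps $f$ from the vertex clusters to the vertices of $Z$. Choose one that minimizes the integer
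$$\sum_{\omega}\ \sum_{e=yy'}d\big(f([\omega]_y),f([\omega]_{y'})\big),$$
where $\omega$ runs over one lift of each chamber of $\mathcal Y$.

Let $\omega$ be a lifted chamber and $V$ a hyperplane of $Z$. The pair $(\omega,V)$ has a pattern, defined up to exchanging the two values, that assigns to $y$ the side of $V$ containing $f([\omega]_y)$. Whether $e$ is cut depends only on $V$ and the $e$-cluster of $\omega$. So we may speak of edge clusters cut by $V$.

For a $y$-cluster $x$, let $r(x,V)$ be the total size of the clusters in $\operatorname{Edge}(x)$ that are cut by $V$. We claim that
$$r(x,V)\le N|x|/2.\tag{7.1}$$
The terms of the sum that involve the orbit of $x$ are the distances from $f(x)$ to the $N|x|$ points $f([\omega]_{y'})$, where $\omega\in x$ and $y'$ is adjacent to $y$. If (7.1) fails, more than half of these points lie in the halfspace of $V$ that does not contain $f(x)$. Take the first edge of a shortest path from $f(x)$ to this halfspace. Its dual hyperplane separates $f(x)$ from the whole halfspace. Moving $f(x)$ across this edge, equivariantly, decreases the sum. This proves (7.1).

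**Step 2: the case where every pattern is constant.**

Suppose that every pair $(\omega,V)$ has constant pattern. Then each lifted chamber $\omega$ has a single image vertex $f(\omega)$. The map $H\omega\mapsto H(\omega,f(\omega))$ lifts $\mathcal Y$ to the cover $H\backslash(\tilde X\times Z^{(0)})$ of $X$.

The chambers of a cluster lift to chambers that still share the corresponding vertex or edge. So the lift is a $\delta$-stable configuration with the same clusters. The components of this cover are the spaces $\operatorname{Stab}_H(z)\backslash\tilde X$ for vertices $z$ of $Z$. Hence some vertex stabilizer is $\delta$-stable.

From now on, assume that some pattern is not constant. Let $\mathcal C$ be the set of $H$-orbits of pairs $(\omega,V)$ with non-constant pattern. It is finite, since only finitely many hyperplanes separate two vertices of $Z$. Let $\mathcal C^*\subseteq\mathcal C$ consist of the pairs whose pattern is not sparse.

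**Step 3: a definite proportion of $\mathcal C$ is not sparse.**

We show that if $\lambda<\delta^2/(32000N^2)$, then
$$|\mathcal C|\le(1+2^N/\eta)\,|\mathcal C^*|.\tag{7.2}$$

For a $y$-cluster $x$ and a hyperplane $V$, let $a(x,V)$ be the number of $\omega\in x$ such that the pattern of $(\omega,V)$ is sparse and $y$ is rare. Let $b(x,V)$ be the number of $\omega\in x$ whose pattern is not sparse. The following sums run over the $H$-orbits of pairs $(x,V)$.

We have $\sum b=2^N|\mathcal C^*|$. Also $\sum a\ge|\mathcal C\setminus\mathcal C^*|$, because a non-constant sparse pattern has a rare vertex. So (7.2) follows if $\sum b\ge\eta\sum a$. Suppose toward a contradiction that $\sum b<\eta\sum a$.

The sum $\sum r$ counts each cut edge of each pair twice. In a sparse pattern every cut edge has a rare endpoint, and any pattern has at most $N2^{N-1}$ cut edges. Hence $\sum r\le2N\sum a+N\sum b$, and so $\sum(r/N+b/\eta)\le4\sum a$. There is therefore a pair $(x,V)$ with
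$$a>0,\qquad r\le4Na,\qquad b\le4\eta a.$$

Let $\mathcal A\subseteq x$ be the set of chambers counted by $a$, and put $\alpha=a/|x|$. Each chamber of $\mathcal A$ lies in at least $(1-\eta)N$ cut clusters of $\operatorname{Edge}(x)$. So $(1-\eta)Na\le r$, and (7.1) gives $\alpha\le0.6$. We will show that $\mathcal A$ violates (S2).

First we check that $a\ge\lambda D$. Call $\xi\in\operatorname{Edge}(x)$ *heavy* if $|\xi\cap\mathcal A|\ge|\xi|/40$. There are at most $r/40\le Na/10$ incidences between chambers of $\mathcal A$ and cut clusters that are not heavy. So at least half of the chambers of $\mathcal A$ lie in at most $N/5$ such clusters, and therefore lie in at least $N/2$ heavy clusters.

By Observation 3.4 and (S1), each of these chambers has an independent pair $e,e'$ at $y$ with $\rho_e,\rho_{e'}\ge\delta/40$. Summing Lemma 6.2 over all independent pairs gives
$$\frac12\Big(\frac\delta{40}\Big)^2\le N^2\Big(\frac{8a}D+2\lambda\Big).$$
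By the bound on $\lambda$, this forces $a\ge\lambda D$.

Next we bound the left side of (S2). Put $\varphi(s,w)=s\log(\mathrm ew/s)$ for $0\le s\le w$, with $\varphi(0,w)=0$. This function is increasing in both variables. It is also concave and homogeneous, and hence superadditive. The term of $\xi$ in (S2) is at most $\varphi(s,|\xi|)$, both for $s=|\xi\cap\mathcal A|$ and for $s=|\xi\setminus\mathcal A|$.

For the uncut clusters, take $s=|\xi\cap\mathcal A|$. These numbers sum to at most $\eta Na$. So the uncut clusters contribute at most
$$\varphi(\eta Na,\,N|x|)=Na\,\eta\log\frac{\mathrm e}{\eta\alpha}.$$

For the cut clusters, take $s=|\xi\setminus\mathcal A|$. A chamber of $x\setminus\mathcal A$ with sparse pattern lies in at most $\eta N$ cut clusters of $\operatorname{Edge}(x)$. So these numbers sum to at most $\eta N|x|+Nb\le5\eta Na/\alpha$. They also sum to at most $r\le4Na$. With $t=\min\{4,5\eta/\alpha\}$, the cut clusters therefore contribute at most
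$$\varphi(tNa,\,4Na)=Na\,t\log\frac{4\mathrm e}t.$$

By (3.1), the total is less than $\frac N{18}a\log(1/\alpha)$. This contradicts (S2) and proves (7.2).

**Step 4: finding the dense subgroup.**

Let $\mathcal H$ be the set of hyperplanes of $Z$. Regard $\mathcal C$ as a family in the cover $Y=H\backslash(\tilde X\times\mathcal H)$ of $X$. The components of $Y$ are the spaces $\operatorname{Stab}_H(V)\backslash\tilde X$.

There are $2^{2^N}$ patterns. So there is a subfamily $\mathcal Z\subseteq\mathcal C^*$ with $|\mathcal Z|\ge2^{-2^N}|\mathcal C^*|$ whose members all have the same set $S$ of cut edges.

Let $e\in S$ and $(\omega,V)\in\mathcal Z$. Then $(\omega_1,V)\in\mathcal C$ for every $\omega_1$ in the $e$-cluster of $\omega$. By (S1), every edge of $Y$ over $e$ that is used by $\mathcal Z$ therefore lies in at least $\delta d_e$ chambers of $\mathcal C$. By (7.2),
$$s_e(\mathcal Z)\le\frac{|\mathcal C|}{\delta|\mathcal Z|}\le\frac{2^{2^N}(1+2^N/\eta)}\delta.$$
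This bound depends only on $k$ and $\delta$.

By Proposition 3.7, the closure of $S$ contains all the rungs of a marked face. Take $\lambda_0$ small enough for Step 3 and Lemma 5.4. Then some subfamily of $\mathcal Z$ has spread at most $K^*$ at these rungs, where $K^*$ depends only on $k$ and $\delta$. Lemma 5.5 gives the second alternative of (2), with $K'=2^N\max\{K^*,1/\delta\}$. ∎

### 7.2 Proofs of the Main Theorems

**Theorem 7.2.** *For all $k\geq0$ and $K\geq1$ there is $\lambda(k,K)>0$ with the following property. If $X$ is a $\lambda$-model of level $k$ with $\lambda\le\lambda(k,K)$, then every $K$-dense subgroup of $\pi_1X$ has depth greater than $k$.*

*Proof.* The case $k=0$ is Lemma 5.3. For $k\ge1$, take $\delta$ from Proposition 6.4, and then $K'$ and $\lambda_0$ from Proposition 7.1. Put $\lambda(k,K)=\min\{\lambda_0,\lambda(k-1,K')\}$. By induction and Lemma 2.2(1), no group in $\mathcal D_{k-1}$ contains a subgroup isomorphic to a $K'$-dense subgroup of $\pi_1X'$.

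Let $\mathcal E$ be the class of groups that are not isomorphic to a $\delta$-stable subgroup of $\pi_1X$. It contains $\mathcal D_{k-1}$ by Proposition 7.1(1). It is closed under the first operation of Definition 1.2, because stability passes to finite index subgroups. It is closed under the second by Proposition 7.1(2). Hence $\mathcal D_k\subseteq\mathcal E$. By Proposition 6.4, no $K$-dense subgroup lies in $\mathcal E$. ∎

*Proof of Theorem 2.* Put $K=2^{1+\dim Q_n}$. By Proposition 4.3, there is a $\lambda$-model $X$ of level $n$ with $\lambda\le\lambda(n,K)$. The group $\pi_1X$ is $K$-dense, so it has depth greater than $n$ by Theorem 7.2.

By Proposition 4.4, $\pi_1X$ is hyperbolic and cocompactly cubulated, and it has a finite $2$-dimensional classifying space. By Theorem 1.1, it has a compact special subgroup of finite index. This subgroup has the same depth by Lemma 2.2(1). ∎

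*Proof of Theorem 1.* Take $G$ from Theorem 2 with depth greater than $n+1$. By the Stallings–Swan theorem, a subgroup of $G$ either has cohomological dimension $2$ or is free. Free groups have depth at most $1$. If (1), (2) or (3) failed, Lemma 2.2 would therefore give $\operatorname{depth}G\le n+1$.

The last assertion of (1) follows because an $n$-dimensional right-angled Artin group acts freely on an $n$-dimensional CAT(0) cube complex. ∎

Lemma 2.2(4) gives more than Theorem 1(3): in every such hierarchy, some edge group has depth greater than $n$.

## 8 Aspherical 4-Manifolds

We now embed the groups of Theorem 2 in $4$-manifold groups, using Davis's reflection group trick [Dav08, Section 11.1]. A version of the trick that preserves hyperbolicity and virtual specialness in all dimensions is given in [AOS23]. In dimension $4$ the original construction suffices.

**Proposition 8.1.** *Let $G$ be a hyperbolic virtually compact special group with a finite $2$-dimensional classifying space. Then $G$ embeds in $\pi_1M$ for some closed aspherical $4$-manifold $M$ whose fundamental group is hyperbolic and virtually compact special.*

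*Proof.* Thicken the classifying space to a compact aspherical $4$-manifold $P$ with nonempty boundary. By Przytycki and Świątkowski [PŚ09], every $3$-dimensional simplicial complex has a flag-no-square subdivision. Let $L$ be a flag-no-square triangulation of $\partial P$, and let $\tilde L$ be its preimage in the universal cover of $P$. Then $\tilde L$ is also flag-no-square.

Let $W$ be the right-angled Coxeter group with nerve $\tilde L$, and put $\Gamma=W\rtimes G$. By the reflection group trick, $\Gamma$ acts properly and cocompactly on a contractible $4$-manifold, and the kernel of the natural map $\Gamma\to(\mathbb Z/2)^{L^{(0)}}$ acts freely. Let $M$ be the quotient by this kernel, which contains $G$.

**$\Gamma$ is hyperbolic.** The Davis cube complex of $W$ has links isomorphic to $\tilde L$, so it is hyperbolic. The group $\Gamma$ acts on it cocompactly, with finite edge stabilizers and with vertex stabilizers conjugate to $G$.

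Each edge lies in finitely many squares, and embedded cycles of bounded length bound disks of bounded area. So each edge lies in only finitely many embedded cycles of any given length; that is, the $1$-skeleton is fine. By [Bow12], $\Gamma$ is hyperbolic relative to $G$. Since $G$ is hyperbolic, so is $\Gamma$ [Osi06, Corollary 2.41].

**$\Gamma$ is virtually compact special.** For $S\subseteq L^{(0)}$, let $\Gamma_S$ be generated by $G$ and the Coxeter generators over $S$. This is a retract of $\Gamma$, so it is hyperbolic.

Let $v\notin S$ be a vertex of $L$ with a lift $\tilde v$. Let $C$ be generated by the neighbors of $\tilde v$ that lie over $S$. The lifts of $v$ are pairwise non-adjacent, and $G$ permutes them freely and transitively. Comparing presentations gives
$$\Gamma_{S\cup\{v\}}=\Gamma_S*_C(C\times\mathbb Z/2).$$

Killing $G$ maps $\Gamma$ onto the right-angled Coxeter group with nerve $L$. It maps $C$ isomorphically onto a standard subgroup, which is a retract of that Coxeter group. So $C$ is a retract of $\Gamma$, and hence is quasiconvex in $\Gamma_{S\cup\{v\}}$. The group $C\times\mathbb Z/2$ is a hyperbolic right-angled Coxeter group, so it is cocompactly cubulated.

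Starting from $\Gamma_\emptyset=G$, Theorem 1.1 and induction show that every $\Gamma_S$ is virtually compact special. Taking $S=L^{(0)}$ gives $\Gamma$. ∎

*Proof of Theorem 3.* Apply Proposition 8.1 to a group from Theorem 2. By Lemma 2.2(1), every finite index subgroup of $\pi_1M$ has depth greater than $n$. The statement about cube complexes follows from Lemma 2.2(2).

The fundamental group of a compact $3$-manifold has depth at most $3$. Indeed, by prime decomposition, geometrization and the Virtual Haken Theorem [Ago13], it has a virtual hierarchy that terminates in trivial groups and whose edge groups are fundamental groups of compact surfaces. Lemma 2.2(4) then applies.

Suppose a finite cover of $M$ could be reduced to simply connected pieces by cutting along two-sided $\pi_1$-injective compact $3$-manifolds. This would give a virtual hierarchy for $\pi_1M$ with trivial terminal groups and with edge groups of depth at most $3$. By Lemma 2.2(4), $\pi_1M$ would have depth at most $4\le n$, a contradiction. ∎
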